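\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\vol}{vol}

\title{Sums of Dilates in $\Zp$ for All Sizes and All Multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $|A+\lambda A|$ for $A\subset\Zp$, with no restriction on the size of $A$ or on the non-zero residue $\lambda$. Let $m=\min\{|A|,p/|A|\}$, and let $H_p(\lambda)$ be the least value of $|a|\prod(1+|\theta_i|)$ over the non-zero integer polynomials $a\prod(x-\theta_i)$ that vanish at $\lambda$ modulo $p$. We prove that
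$$|A+\lambda A|\,\ge\,\min\Big\{H_p(\lambda),\,e^{\sqrt{2\log m}}\Big\}^{1-o(1)}|A|$$
as $m\to\infty$, uniformly in $p$ and $\lambda$. We also construct sets showing that this is best possible for every $\lambda$ and at every scale.
\end{abstract}
\maketitle

\section{Introduction}

Lower bounds for sumsets are a central theme of additive combinatorics. Among the simplest sumsets that are sensitive to arithmetic are the \emph{sums of dilates}
$$A+\lambda A=\{a+\lambda a' : a,a'\in A\},$$
and the basic problem is to decide how small the ratio $|A+\lambda A|/|A|$ can be.

In characteristic zero a good deal is known. For $\lambda\in\ZZ$, Bukh~\cite{Bukh} proved that $|A+\lambda A|\ge(|\lambda|+1)|A|-o(|A|)$, and Balog and Shakan~\cite{BS} reduced the error to a constant. Following Krachun and Petrov~\cite{KP}, define the \emph{height} of a non-zero polynomial $g=a\prod_{i=1}^d(x-\theta_i)$ to be
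$$H(g)=|a|\prod_{i=1}^d(1+|\theta_i|).$$
They proved the next theorem for algebraic integers, and Conlon and Lim~\cite{CLalg} proved it in general.

\begin{theorem*}[Krachun--Petrov, Conlon--Lim]
If $\theta$ is algebraic with minimal polynomial $g\in\ZZ[x]$, then $|A+\theta A|\ge H(g)|A|-o(|A|)$ for finite $A\subset\CC$.
\end{theorem*}

For transcendental $\theta$ the least ratio is $\exp(\Theta(\sqrt{\log|A|}))$, by a construction of Konyagin and {\L}aba~\cite{KL} and a theorem of Conlon and Lim~\cite{CLtr}.

The picture in $\Zp$ is much less complete. The Cauchy--Davenport theorem gives $|A+\lambda A|\ge\min\{2|A|-1,p\}$, and Plagne~\cite{Plagne} improved the constant $2$ slightly. Fiz Pontiveros~\cite{FP} used rectification to transfer Bukh's theorem to sets whose density is exponentially small in a power of $|\lambda|$. He also showed that it fails for dense sets, and asked how the minimum depends on the density. Conlon and Lim~\cite{CLp} proved that for density $\alpha$, when $p\to\infty$ and then $\lambda\to\infty$, the least ratio lies between $\exp(c\log^{1/7}(1/\alpha))$ and $\exp(C\log^{1/2}(1/\alpha))$.

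In these last two papers $\lambda$ is an integer that stays fixed as $p$ grows. They do not apply to a general residue, or tell us what happens for such a residue when $|A|$ is a power of $p$. Every residue satisfies many polynomial equations, and it is not clear in advance which of them a set can exploit. We show that only one matters.

\begin{definition}
For a non-zero $\lambda\in\Zp$ and $m>1$, let
$$H_p(\lambda)=\min\big\{H(g): 0\ne g\in\ZZ[x],\ g(\lambda)\equiv0 \bmod p\big\}$$
and
$$\Phi_p(\lambda,m)=\min\big\{\log H_p(\lambda),\,\sqrt{2\log m}\big\}.$$
\end{definition}

The height is multiplicative, and it bounds every coefficient of $g$. If $g\in\ZZ[x]$ has degree $d$ and $g(0)\ne0$, then $1+|\theta_i|\ge2|\theta_i|^{1/2}$ gives
\begin{equation}\label{degree}
H(g)\ge2^d.
\end{equation}
Since $H(x)=1$, the minimum exists. The constant polynomial $p$ shows that $H_p(\lambda)\le p$. Our main result is the following.

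\begin{theorem}\label{lower}
There is an absolute constant $C$ such that, for every prime $p$, every non-zero $\lambda\in\Zp$ and every $A\subset\Zp$ with $m=\min\{|A|,p/|A|\}>1$,
$$\log\frac{|A+\lambda A|}{|A|}\,\ge\,\Big(1-\frac{C}{(\log m)^{1/9}}\Big)\,\Phi_p(\lambda,m).$$
\end{theorem}

This is sharp for all multipliers and at all scales.

\begin{theorem}\label{upper}
There is an absolute constant $C$ such that, for every prime $p$, every non-zero $\lambda\in\Zp$ and every $z$ with $m=\min\{z,p/z\}\ge C$, some $A\subset\Zp$ satisfies $\big|\log|A|-\log z\big|\le C(\log m)^{3/4}$ and
$$\log\frac{|A+\lambda A|}{|A|}\,\le\,\Big(1+\frac{C}{(\log m)^{1/4}}\Big)\,\Phi_p(\lambda,m).$$
\end{theorem}

So there are just three reasons for $A+\lambda A$ to be small: $A$ is small, $A$ is dense, or $\lambda$ is the reduction of an algebraic number of small height. In particular we have an inverse theorem with the optimal threshold.

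\begin{corollary}
Fix $\delta>0$. If $|A+\lambda A|\le K|A|$ and $\log m\ge(\frac12+\delta)\log^2K$, then $\lambda$ is a root modulo $p$ of a non-zero integer polynomial of height at most $K^{1+o(1)}$, as $m\to\infty$.
\end{corollary}

When $\log H_p(\lambda)=o((\log m)^{1/9})$, Theorem~\ref{lower} gives the exact constant:
\begin{equation}\label{exact}
|A+\lambda A|\ge(1-o(1))H_p(\lambda)|A|.
\end{equation}
Suppose that $\lambda$ is a root modulo $p$ of a fixed irreducible non-constant $g\in\ZZ[x]$. Taking resultants with the finitely many competitors shows that $H_p(\lambda)=H(g)$ for large $p$. Thus \eqref{exact} is the analogue in $\Zp$ of the theorem quoted above, and it holds as soon as $|A|\to\infty$ and $|A|/p\to0$. For integer multipliers, the setting of~\cite{FP}, we obtain the following.

\begin{corollary}\label{integers}
Let $\lambda_1,\lambda_2$ be non-zero coprime integers, let $M=|\lambda_1|+|\lambda_2|$ and let $p>M^{1+\log_2M}$. If
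$$e^{\frac12\log^2M}\le|A|\le p\,e^{-\frac12\log^2M},$$
then $|\lambda_1A+\lambda_2A|\ge M^{1-C(\log m)^{-1/9}}|A|$. Neither constant $\frac12$ can be lowered.
\end{corollary}

At the other extreme, counting polynomials with \eqref{degree} shows that $\log^2H_p(\lambda)\ge\frac23\log p$ for all but $O(p^{0.97})$ residues $\lambda$. For all these residues $\Phi_p(\lambda,m)=\sqrt{2\log m}$ whenever $m\le p^{1/3}$.

The difficulty in Theorem~\ref{lower} is that a set with ratio $K$ cannot be rectified at these densities. Nor can it be replaced by a progression using Freiman's theorem, since that loses at least a power of $K$. We get round this by amplification. We find a progression on which the operation $B\mapsto B+\lambda B$ can be \emph{iterated} $n$ times at a total cost of $K^{(1+o(1))n}$, and against this the losses in Freiman's theorem are negligible. The problem then becomes one about convex bodies and a pair of integer matrices, which we solve using Kronecker's classification of matrix pencils.

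Sections~\ref{sec:entropy} and~\ref{sec:periods} adapt known methods. Minimising an entropy functional is the idea of Gowers, Green, Manners and Tao~\cite{GGMT}. Raghavan~\cite{Raghavan} showed that minimisers have polynomial growth, and the passage from polynomial growth to progressions is due to Sanders~\cite{Sanders}. Entropy maximised over couplings appears in~\cite{GMT}. We prove the variants that we need. The new ingredients are the coupling in Section~\ref{sec:amplify} and the trichotomy in Section~\ref{sec:convex}.

\section{An entropy minimiser}\label{sec:entropy}

We begin the proof of Theorem~\ref{lower}. Put
$$\ell=\log m,\qquad k=\log\big(|A+\lambda A|/|A|\big).$$
We may assume that $\ell$ is larger than any given absolute constant and that $k\le\sqrt{2\ell}$. Cauchy--Davenport gives $k\ge\log\frac32$. Set
$$\epsilon=\ell^{-1/9},\quad n=\lceil\epsilon^{-2}\log\ell\rceil,\quad R=\lceil\ell\rceil,\quad N=R^{40},\quad F=(\epsilon^{-1}+3)k,$$
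so that
\begin{equation}\label{params}
F\log R=O(\epsilon nk),\qquad nF=O(\ell^{5/6}\log\ell)=o(\epsilon\ell).
\end{equation}
All implied constants are absolute.

We write $\HH$ for Shannon entropy, and $c\mu$ for the image of a distribution $\mu$ on $\Zp$ under multiplication by $c$. Let $\MM(\mu,\nu)$ be the maximum of $\HH(X+\lambda Y)$ over all couplings of $X\sim\mu$ and $Y\sim\nu$. We shall need to condition $X$ and $Y$ while keeping them on an equal footing, and so we work with random distributions.

\begin{definition}
An \emph{ensemble} $V$ is the law of a random distribution $\mu$ on $\Zp$ that takes finitely many values. We set $\HH(V)=\EE\,\HH(\mu)$ and
$$\sigma(V)=\EE\,\HH(\mu*\mu')-\HH(V),\qquad\kappa(V)=\min\EE\,\MM(\mu,\nu)-\HH(V).$$
Here $\mu'$ is an independent copy of $\mu$, and the minimum is over all pairs $(\mu,\nu)$ with both marginals $V$. A pair attaining it is \emph{optimal} for $V$.
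\end{definition}

Both $\sigma$ and $\kappa$ are non-negative. Consider
$$\Theta(V)=\epsilon^{-1}\kappa(V)+\sigma(V)+\frac1n\big|\HH(V)-\log|A|\big|.$$
The Pl\"unnecke--Ruzsa inequality gives $|A+A|\le e^{2k}|A|$. Hence $\Theta\le F-k$ for the ensemble that is always uniform on $A$. Fix an ensemble $W$ with
$$\Theta(W)\le F-k\qquad\text{and}\qquad\Theta(W)\le\inf\Theta+kR^{-41}.$$
In particular,
\begin{equation}\label{basic}
\sigma(W)\le F,\qquad\big|\HH(W)-\log|A|\big|\le nF.
\end{equation}
The point of this choice is that every linear form in copies of $W$ is almost as good as $W$ itself.

\begin{lemma}\label{forms}
Let $q\le R^{41}$. Let $(\mu_i)_{i\le q}$ and $(\nu_i)_{i\le q}$ be random families with the same joint law, such that each pair $(\mu_i,\nu_i)$ is optimal for $W$. Given non-zero $c_i\in\Zp$, put
$$\omega=c_1\mu_1*\dots*c_q\mu_q,\qquad\omega'=c_1\nu_1*\dots*c_q\nu_q,$$
and let $V$ be the law of $\omega$. Then
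$$\epsilon^{-1}\big(\EE\,\MM(\omega,\omega')-\HH(V)\big)+\sigma(V)\le F+\frac{\HH(V)-\HH(W)}n.$$
Both terms on the left are non-negative.
\end{lemma}

\begin{proof}
Given the two families, let $(X_i)$ have law $\bigotimes\mu_i$, and put $S=\sum c_iX_i$. For $j<q$, let $W_j$ be the ensemble of conditional laws of $X_j$ given $(\mu_i)$, $S$ and $X_1,\dots,X_{j-1}$. The map $(X_i)\mapsto(S,X_1,\dots,X_{q-1})$ is a linear bijection, so
\begin{equation}\label{chain}
q\HH(W)=\HH(V)+\sum_{j<q}\HH(W_j),\qquad\HH(W_j)\le\HH(W).
\end{equation}

Let $(Y_i)$ have law $\bigotimes\nu_i$, and put $S'=\sum c_iY_i$. We couple $(X_i)$ with $(Y_i)$ in stages. First couple $S$ with $S'$ so as to attain $\MM(\omega,\omega')$. Then, for $j=1,\dots,q-1$, couple the conditional laws of $X_j$ and $Y_j$ so as to attain $\MM$. These two conditional laws form a pair with both marginals $W_j$.

Put $Z_i=X_i+\lambda Y_i$. Given the families, the entropy of $(Z_i)$ is at most $\sum\MM(\mu_i,\nu_i)$. It also equals the entropy of $(S+\lambda S',Z_1,\dots,Z_{q-1})$. Expand this by the chain rule, and condition the term for $Z_j$ further on $S,S'$ and the earlier $X_i,Y_i$. This gives
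$$q\big(\kappa(W)+\HH(W)\big)\ge\EE\,\MM(\omega,\omega')+\sum_{j<q}\big(\kappa(W_j)+\HH(W_j)\big).$$
By \eqref{chain},
$$q\kappa(W)\ge\EE\,\MM(\omega,\omega')-\HH(V)+\sum_{j<q}\kappa(W_j).$$
The same calculation, with $Z_i=X_i+X_i'$ for an independent copy of the whole system, gives $q\sigma(W)\ge\sigma(V)+\sum_{j<q}\sigma(W_j)$. By the choice of $W$,
$$\epsilon^{-1}\kappa(W_j)+\sigma(W_j)\ge\epsilon^{-1}\kappa(W)+\sigma(W)-\frac{\HH(W)-\HH(W_j)}n-kR^{-41}.$$
Sum this over $j$ and use \eqref{chain} again to obtain the inequality. The last assertion holds because $\MM(\omega,\omega')\ge\HH(\omega)$.
\end{proof}

Let $S_q$ be the ensemble of convolutions of $q$ independent samples of $W$.

\begin{corollary}\label{growth}
For $q\le R^{41}$ we have $\HH(S_q)-\HH(W)=O(F\log R)$ and $\sigma(S_q)=O(F)$.
\end{corollary}

\begin{proof}
Put $y(q)=\HH(S_q)-\HH(W)$, a non-decreasing function with $y(1)=0$. Lemma~\ref{forms}, applied to independent optimal pairs, gives
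$$y(2q)-y(q)=\sigma(S_q)\le F+y(q)/n.$$
Hence $y(2^j)\le jF(1+1/n)^j$ in the range that we need, where $j=O(\log R)=o(n)$.
\end{proof}

\section{Almost periods}\label{sec:periods}

We next find a large progression under which $S_N$ is almost invariant. For an ensemble $V$ and $x\in\Zp$, let
$$\|x\|_V=\EE\,\dTV(\mu,\mu+x),\qquad\mu\sim V,$$
where $\dTV$ is total variation distance and $\mu+x$ is the translate of $\mu$. This function is symmetric and subadditive in $x$. It does not increase when $\mu$ is convolved with another distribution.

\begin{lemma}\label{size}
Let $\mu\sim V$, and let $X,X'$ be independent samples of $\mu$. Let $T\subset\Zp$.
\begin{itemize}
\item[(i)] If $\mathbb P(X-X'\in T)\ge\frac12$, then $\log|T|\ge\HH(V)-O(\sigma(V)+1)$.
\item[(ii)] If $\|x\|_V\le\frac1{10}$ for all $x\in T$, then $\log|T|\le\HH(V)+O(\sigma(V)+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be a random set that is independent of $X$ given $\mu$. Let $h$ be the entropy of the conditional law of $X$ given $\mu$, $E$ and $1_{X\in E}$. Then $\HH(V)-\log2\le\EE h\le\HH(V)$. A convolution has at least the entropy of either factor, and conditioning reduces entropy. So $\EE\max(h,h')\le\HH(V)+\sigma(V)$ for an independent copy $h'$, and therefore
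$$\EE|h-\EE h|\le\EE|h-h'|\le2(\sigma(V)+\log2).$$
Thus every event of probability at least $\frac12$ contains an outcome with $h=\HH(V)+O(\sigma(V)+1)$.

For (i), take $E=X'+T$. On the event $X\in E$ we have $h\le\log|T|$.

For (ii), take $E=\{x:\mu(x)\le2/|T|\}$, and let $u$ be uniform on $T$. Since $\mu*u\le1/|T|$ everywhere, $1-\mu(E)\le2\dTV(\mu,\mu*u)$. Hence $\mathbb P(X\in E)\ge\frac45$. With probability at least $\frac45-\frac14$ we have both $X\in E$ and $\mu(E)\ge\frac14$, and then $h\ge\log(|T|/8)$.
\end{proof}

Write $T^{+j}$ for the $j$-fold sumset of $T$. By a \emph{progression} of rank $D$ we mean a set
\begin{equation}\label{prog}
Q=\Big\{\sum_{i=1}^Da_iv_i: a_i\in\ZZ,\ |a_i|\le b_i\Big\},
\end{equation}
where the $b_i$ are positive integers. We use the discrete John theorem of Tao and Vu~\cite{TV}: the set of lattice points in a symmetric convex body of dimension $d$ contains a progression of rank at most $d$ that includes a proportion $(2d)^{-O(d)}$ of them.

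\begin{lemma}\label{bohr}
Let $T\subset\Zp$ be symmetric and contain $0$. Suppose that $T^{+R^6}\ne\Zp$ and $|T^{+R^6}|\le e^\Delta|T|$, where $1\le\Delta\le R$. Then $T^{+R^6}$ contains a progression $Q$ of rank at most $\Delta/\log R$ with $|Q|\ge e^{-O(\Delta)}|T|$.
\end{lemma}

\begin{proof}
By the pigeonhole principle there is $1\le j\le2R^4$ such that $J=T^{+j}$ satisfies $|J+T|\le(1+R^{-3})|J|$. Let $u$ be uniform on $J$, so that $\hat u$ is real. Put $\Gamma=\{\xi:|\hat u(\xi)|\ge\frac12\}$ and
$$B(\rho)=\{x:\|\xi x/p\|_{\RR/\ZZ}\le\rho\text{ for all }\xi\in\Gamma\}.$$
For $x\in T$ we have $|J\triangle(J+x)|\le2R^{-3}|J|$. So $|e^{2\pi i\xi x/p}-1|\le4R^{-3}$ for $\xi\in\Gamma$, and $T\subset B(R^{-3})$. For $x\in B(\frac1{10})$, Fourier inversion and Parseval's identity give
$$u^{*2R}(x)\ge\frac1{2p}\sum_\xi\hat u(\xi)^{2R}-\frac3{2p}\sum_{\xi\notin\Gamma}\hat u(\xi)^{2R}\ge\frac1{2|J^{+R}|}-\frac{3\cdot4^{1-R}}{2|J|}>0,$$
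because $|J^{+R}|\le e^R|J|$. Hence $B(\frac1{10})\subset T^{+R^6}$. In particular $\Gamma\ne\{0\}$.

Let $\mathcal L\subset\RR^\Gamma$ be the lattice of vectors congruent modulo $1$ to $(\xi x/p)_{\xi\in\Gamma}$ for some $x$, with the supremum norm. For $\rho<\frac12$, its points of norm at most $\rho$ correspond bijectively to $B(\rho)$. Let $d$ be the dimension of the span of the points of norm at most $R^{-3}$. Choose $d'=\min\{d,2R\}$ independent such points.

By a volume argument, the ball of radius $\frac1{40}$ in their span contains at least $R^{d'}$ points at mutual distances greater than $(2R+2)R^{-3}$. Each is within $R^{-2}$ of $\mathcal L$. Rounding them gives $R^{d'}$ disjoint translates of $B(R^{-3})$ inside $B(\frac1{10})$. So $R^{d'}\le e^\Delta$, whence $d=d'\le\Delta/\log R$. Now apply the discrete John theorem to the ball of radius $R^{-3}$ in the $d$-dimensional span, noting that $d\log(2d)=O(\Delta)$.
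\end{proof}

\begin{corollary}\label{periods}
There is a progression $Q$ of rank $O(F)$ with $\log|Q|\ge\HH(W)-O(F\log R)$ such that $\|w\|_{S_N}\le R^{-13}$ for all $w\in Q$.
\end{corollary}

\begin{proof}
By Corollary~\ref{growth} there is $q\le N$ with $\HH(S_{q+1})-\HH(S_q)\le R^{-39}$. Let $\nu\sim S_q$ and $\mu\sim W$ be independent, and let $X,X'$ be independent samples of $\mu$. The difference of entropies is the expected relative entropy of $\nu+X$ with respect to $\nu*\mu$. Pinsker's inequality and the triangle inequality give
$$\EE\|X-X'\|_{S_N}\le\EE\|X-X'\|_{S_q}\le2R^{-39/2}.$$
Let $T=\{x:\|x\|_{S_N}\le R^{-19}\}$. By Markov's inequality and Lemma~\ref{size}(i), $\log|T|\ge\HH(W)-O(F)$. Every $w\in T^{+R^6}$ has $\|w\|_{S_N}\le R^{-13}$. So Lemma~\ref{size}(ii) and Corollary~\ref{growth} give
$$\log|T^{+R^6}|\le\HH(W)+O(F\log R).$$
This is less than $\log p$, by \eqref{params} and \eqref{basic}. Apply Lemma~\ref{bohr} with $\Delta=O(F\log R)$.
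\end{proof}

\section{From sets to progressions}\label{sec:amplify}

Iterating the operation $B\mapsto B+\lambda B$ on a progression produces binomial coefficients. With $Q$ as in \eqref{prog}, put
$$Q^*=\Big\{\sum_{i=1}^D\sum_{j=0}^na_{ij}\lambda^jv_i: a_{ij}\in\ZZ,\ |a_{ij}|\le R^{10}\binom njb_i\Big\}.$$
The next proposition is the heart of the proof.

\begin{proposition}\label{amplify}
The progression of Corollary~\ref{periods} satisfies $D(n+1)\le R$ and
$$\log|Q^*|\le\log|Q|+(1+O(\epsilon))nk.$$
Moreover, $\log|Q|$ and $\log|Q^*|$ are both $\log|A|+O(\epsilon\ell)$.
\end{proposition}

The idea is simple. Let $X_0,X_1,\dots$ be independent and identically distributed. Then
$$U=\sum_j\binom tj\lambda^jX_j\qquad\text{and}\qquad U'=\sum_j\binom tj\lambda^jX_{j+1}$$
have the same law, and $U+\lambda U'$ is the same expression with $t+1$ in place of $t$. Lemma~\ref{forms} therefore bounds the entropy gained at each step. We add some further terms to fill the gaps created by the large coefficients.

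\begin{proof}
For $0\le s,t\le n$, define positive integers $c_{s,t}(j)$ by
$$\sum_{j=0}^tc_{s,t}(j)x^j=\big(1+x+\dots+x^{\min\{s,t\}}\big)(1+x)^{\max\{t-s,0\}}.$$
They are at most $2^n<p$. For $0\le s\le n$ and $1\le i\le N$, let $(\mu^{s,i}_j)_{j\ge0}$ be independent stationary Markov chains in which consecutive terms form an optimal pair for $W$. Let $\omega_t$ be the convolution of all the distributions $c_{s,t}(j)\lambda^j\mu^{s,i}_j$ with $j\le t$. Define $\omega_t'$ in the same way, with $\mu^{s,i}_{j+1}$ in place of $\mu^{s,i}_j$. Let $V_t$ be the law of $\omega_t$, and put $y_t=\HH(V_t)-\HH(W)$.

We claim that for $t<n$,
\begin{equation}\label{pascal}
\MM(\omega_t,\omega'_t)\ge\HH(\omega_{t+1}).
\end{equation}
Fix the chains, and take independent samples $X^{s,i}_j$ and $\tilde X^{s,i}_j$ of each $\mu^{s,i}_j$. Put
$$U=\sum_{s,i,j}c_{s,t}(j)\lambda^jX^{s,i}_j,\qquad U'=\sum_{s,i,j}c_{s,t}(j)\lambda^jY^{s,i}_{j+1},$$
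where $Y^{s,i}_{j+1}=\tilde X^{s,i}_{j+1}$ if $s>t$ and $j<t$, and $Y^{s,i}_{j+1}=X^{s,i}_{j+1}$ otherwise. Then $U\sim\omega_t$ and $U'\sim\omega_t'$. For $s\le t$ we have $c_{s,t}(j)+c_{s,t}(j-1)=c_{s,t+1}(j)$. For $s>t$, all the coefficients at times $t$ and $t+1$ equal $1$. So in $U+\lambda U'$ each $X^{s,i}_j$ has coefficient $c_{s,t+1}(j)\lambda^j$. The remaining terms are independent of these variables, and \eqref{pascal} follows.

By stationarity, Lemma~\ref{forms} applies to $\omega_t$ and $\omega_t'$. Together with \eqref{pascal} it gives
$$y_{t+1}\le(1+\epsilon/n)y_t+(1+3\epsilon)k.$$
Since $V_0=S_{(n+1)N}$, Corollary~\ref{growth} and \eqref{params} give $y_0=O(\epsilon nk)$. Hence $y_n\le(1+O(\epsilon))nk$. Lemma~\ref{forms} also gives $\sigma(V_n)\le F+y_n/n=O(F)$.

It remains to show that $Q^*$ consists of almost periods of $V_n$. We have $c_{0,n}(j)=\binom nj$ and $c_{n,n}(j)=1$. Also $c_{s,n}(j)\le2c_{s+1,n}(j)$, because every coefficient of $(1+x)(1+\dots+x^s)$ is at most $2$. Let $b$ be a positive integer. By repeated division with least remainder, every integer of modulus at most $b\binom nj$ can be written as $\sum_sa_sc_{s,n}(j)$ with integers $|a_s|\le b$. Thus every $x\in Q^*$ has the form
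$$x=\sum_{s,j}c_{s,n}(j)\lambda^jw_{s,j},\qquad w_{s,j}\in Q^{+R^{10}}.$$
For each $s$ and $j$, the distribution $\omega_n$ has a convolution factor that is the dilate by $c_{s,n}(j)\lambda^j$ of a sample of $S_N$. Therefore
$$\|x\|_{V_n}\le\sum_{s,j}\|w_{s,j}\|_{S_N}\le(n+1)^2R^{-3}\le\tfrac1{10}.$$
Lemma~\ref{size}(ii) now gives $\log|Q^*|\le\HH(W)+(1+O(\epsilon))nk$. Since $Q\subset Q^*$, all the assertions follow from Corollary~\ref{periods}, \eqref{params} and \eqref{basic}.
\end{proof}

\section{Convex bodies}\label{sec:convex}

This section is independent of the previous three. Let $\Lambda_0$ and $\Lambda_1$ be lattices in real vector spaces $V_0$ and $V_1$, with volume normalised so that both have covolume $1$. Let $\alpha,\beta:\Lambda_0\to\Lambda_1$ be homomorphisms with $\alpha V_0+\beta V_0=V_1$. Let $\pi_i:\Lambda_i\to\Zp$ be homomorphisms such that
$$\pi_1\alpha=\pi_0,\qquad\pi_1\beta=\lambda\pi_0.$$

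\begin{proposition}\label{trichotomy}
Let $B\subset V_0$ be a symmetric convex body, let $d=\dim V_0\ge1$ and let $L\ge10d^2$. Suppose that
\begin{itemize}
\item[(a)] $\Lambda_0$ is generated by its points in $B/L$, and
\item[(b)] $\ker\pi_0$ has no non-zero point in $LB$.
\end{itemize}
Put $\chi=\log\vol B$ and $\gamma=\log\vol(\alpha B+\beta B)-\chi$. Then $\gamma\ge0$, and
$$\gamma\ge\log H_p(\lambda)\qquad\text{or}\qquad\min\{\chi,\log p-\chi\}\le\tfrac12\gamma^2+\gamma.$$
\end{proposition}

We need three lemmas. The first is Knothe's proof~\cite{Knothe} of the Brunn--Minkowski inequality. We write $h$ for differential entropy, allowing the value $-\infty$.

\begin{lemma}\label{knothe}
Let $Y,Y'$ be log-concave random vectors with values in compact convex sets $S,S'\subset\RR^e$. Then
$$\log\vol(S+S')\ge\sum_{j=1}^e\log\Big(e^{h(Y_j|Y_{<j})}+e^{h(Y'_j|Y'_{<j})}\Big).$$
\end{lemma}

\begin{proof}
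Add to each vector a small independent vector whose density is smooth and is positive exactly on an open cube. This does not decrease the conditional entropies, and it changes the volume by an arbitrarily small amount. So we may assume that each density is smooth and is positive exactly on an open convex set.

Conditional quantiles then give smooth triangular maps $\tau,\tau'$ on $(0,1)^e$ that carry Lebesgue measure to the two laws. They satisfy $\partial_j\tau_j>0$ and $\int\log\partial_j\tau_j=h(Y_j|Y_{<j})$, and similarly for $\tau'$. The map $\tau+\tau'$ is injective, so
$$\vol(S+S')\ge\int\prod_j(\partial_j\tau_j+\partial_j\tau'_j).$$
Apply Jensen's inequality to the logarithm, and then to the convex function $\log(e^a+e^b)$.
\end{proof}

The second lemma is the source of the constant $\sqrt2$. For $\mathbf h\in\RR^r$, put
$$\Psi(\mathbf h)=h_1+h_r+\sum_{i<r}\log(e^{h_i}+e^{h_{i+1}})-\sum_ih_i.$$

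\begin{lemma}\label{wulff}
If $\max h_i\ge1$, then $\Psi(\mathbf h)\ge1$ and $\sum h_i\le\frac12\Psi(\mathbf h)^2+\Psi(\mathbf h)$.
\end{lemma}

\begin{proof}
Let $\phi(u)=-u\log u-(1-u)\log(1-u)$. For $u\in[0,1]$ we have $\log(e^a+e^b)\ge(1-u)a+ub+\phi(u)$. So whenever $1=u_0\ge\dots\ge u_r=0$,
$$\Psi(\mathbf h)\ge\sum_{i=1}^r(u_{i-1}-u_i)h_i+\sum_{i=1}^{r-1}\phi(u_i).$$
Taking every $u_i\in\{0,1\}$ gives $\Psi\ge\max h_i$. Now take $u_i=1-i/r$. The function $\phi$ is unimodal, with integral $\frac12$ and maximum $\log2$, so
$$\Psi+\log2\ge\frac1r\sum h_i+\frac r2.$$
Hence $\sum h_i\le\frac12(\Psi+\log2)^2\le\frac12\Psi^2+\Psi$.
\end{proof}

A \emph{pencil} is a pair of linear maps $\alpha,\beta:P_0\to P_1$ between rational vector spaces. A \emph{subpencil} is a pair of subspaces $U_i\subset P_i$ with $\alpha U_0+\beta U_0\subset U_1$. We use the same letters for their real spans. There are three basic kinds of pencil.
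\begin{itemize}
\item An \emph{expanding chain} is $\QQ^r\to\QQ^{r+1}$, $r\ge0$, with
$$\alpha(x_1,\dots,x_r)=(0,x_1,\dots,x_r),\qquad\beta(x_1,\dots,x_r)=(x_1,\dots,x_r,0).$$
Equivalently, it is $\QQ[x]_{<r}\to\QQ[x]_{\le r}$, where $\alpha$ is inclusion and $\beta$ is multiplication by $x$.
\item A \emph{contracting chain} is the transpose of an expanding one. It is $\QQ^r\to\QQ^{r-1}$, $r\ge1$, where $\alpha$ and $\beta$ delete the first and the last coordinate respectively.
\item A \emph{regular} pencil is a square one with $\det(\beta-x\alpha)\not\equiv0$.
\end{itemize}
Kronecker's theorem~\cite[Chapter XII]{Gantmacher} says that every pencil is a direct sum of chains and a regular pencil. Consequently, a pencil is a sum of expanding chains if and only if $a\alpha+b\beta$ is injective over $\CC$ for all complex $(a,b)\ne(0,0)$.

\begin{lemma}\label{peel}
Let $P$ be a sum of expanding chains, and let $w$ be a non-zero vector of $P_0$ or of $P_1$. Then $w$ lies in a subpencil that is a single expanding chain, and whose quotient is again a sum of expanding chains.
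\end{lemma}

\begin{proof}
Write $P_0=\bigoplus\QQ[x]_{<r_i}$ and $P_1=\bigoplus\QQ[x]_{\le r_i}$, and intersect both with the line $\QQ(x)w$. Let $u$ be a primitive polynomial vector on this line, and let $r=\min_i(r_i-\deg u_i)$. The intersections are $\QQ[x]_{<r}u$ and $\QQ[x]_{\le r}u$. If $(a+bx)w'\in\CC(x)w$, then $w'\in\CC(x)w$. So $a\alpha+b\beta$ is injective on the quotient.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{trichotomy}]
Take a Kronecker decomposition. Let $U'$ be the sum of its contracting chains, and let $U''$ be the sum of $U'$ and the regular part. Put $K_i=U_i'\cap\ker\pi_i$, and let $\iota_i\in\{1,p\}$ be the index of $K_i$ in $U'_i\cap\Lambda_i$. Since $\pi_0=\pi_1\alpha$, we have $\iota_0\le\iota_1$.

\medskip\noindent\emph{Step 1: a filtration.} We refine $0\subset U'\subset U''\subset V$ so that every factor other than $U''/U'$ is a single chain.

Above $U''$ we work upwards. While the remaining quotient is non-zero, so is its source space, because $\alpha V_0+\beta V_0=V_1$. By (a), some $v\in\Lambda_0\cap B/L$ has a non-zero image there. Apply Lemma~\ref{peel} to this image, and call $v$ the \emph{witness} of the resulting chain.

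Inside $U'$ we work downwards. Let $U\ne0$ be the remaining subpencil, a sum of contracting chains. By (b), the lattice $K_0\cap U_0$ has no non-zero point in $LB$. So its dual lattice contains some $\xi\ne0$ with $|\xi|\le d^2/L$ on $B\cap U_0$. This is Mahler's transference bound, which follows from Minkowski's theorem and the inequality $\vol(S)\vol(S^\circ)\ge4^e/(e!)^2$ in dimension $e$. Apply Lemma~\ref{peel} to $\xi$ in the transpose of $U$, and take annihilators. We obtain a smaller sum of contracting chains. The quotient of $U$ by it is a single contracting chain, on which $\xi$ is a non-zero functional. Call $\xi$ its witness.

\medskip\noindent\emph{Step 2: coordinates.} In each $V_i$ we list the coordinates factor by factor, starting with the top quotient. In each chain we use the flag defined by the order of the coordinates displayed above. Choose bases adapted to these flags, consisting of a basis of $K_i$ and lifts of a basis of $\Lambda_i/(\Lambda_i\cap U_i')$. Volume in these coordinates is $\vol/\iota_i$.

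In these bases, the regular factor has $g=\det(\beta-x\alpha)\in\ZZ[x]$, with $g=1$ if this factor is zero. We now change the coordinates of this factor orthogonally, so as to put it in real generalised Schur form~\cite[\S7.7]{GVL}. Thus $\alpha$ and $\beta$ become block triangular, with a $1\times1$ block for each real or infinite root and a $2\times2$ block for each pair of non-real roots.

Let $X$ be uniform on $B$, and let $h_i$ be the entropy of its $i$th coordinate given the earlier ones. Let $\chi',\chi'',\chi'''$ be the sums of the $h_i$ over the contracting, regular and expanding factors. Then
\begin{equation}\label{chi}
\chi=\log\iota_0+\chi'+\chi''+\chi'''.
\end{equation}

Suppose that $v\in B/L$ has first non-zero coordinate $v_i$, with $|v_i|\ge1$. We claim that
\begin{equation}\label{chord}
h_i\ge\log(2L/d)\ge1.
\end{equation}
Indeed, the earlier coordinates are functions of $X$ modulo $\RR v$, so $h_i\ge h(X_i\,|\,X\bmod\RR v)$. Let $\bar B$ be the projection of $B$ along $v$, and normalise its volume so that $v$ has unit length. The last entropy is then at least $\log\vol B-\log\vol\bar B$. The length of the chord of $B$ in direction $v$ is a concave function on $\bar B$, and it is at least $2L$ at the origin. So $\vol B\ge(2L/d)\vol\bar B$, which proves \eqref{chord}.

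Applying \eqref{chord} to the witnesses, we see that every expanding chain has some $h_i\ge1$. Similarly, every contracting chain has some $h_i\le-1$. To see this, write its witness $\xi$ as an integer combination of the coordinates of the chain, and let $x_i$ be the last one that occurs. Two points of $B$ that agree before $x_i$ differ by a vector $w\in2B\cap U_0$, and $|w_i|\le|\xi(w)|\le2d^2/L\le\frac15$.

\medskip\noindent\emph{Step 3: the volume.} Apply Lemma~\ref{knothe} to $\alpha X$ and $\beta X$. Consider a coordinate of $\alpha X$ or $\beta X$ in a chain which, in the standard form of the chain, equals $x_i$. In our bases it is a non-zero integer multiple of $X_i$ plus a function of $X_{<i}$. The coordinates before it are functions of $X_{<i}$. So its conditional entropy is at least $h_i$.

It follows that an expanding chain with entropies $\mathbf h=(h_1,\dots,h_r)$ contributes at least $\sum h_i+\Psi(\mathbf h)$. A contracting chain contributes at least
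$$\sum_{i<r}\log(e^{h_i}+e^{h_{i+1}})=\sum h_i+\Psi(-\mathbf h).$$
In the regular factor, a block $(a,b)$ of size $1$ contributes at least $h_i+\log(|a|+|b|)$. By the convexity of $\log(e^a+e^b)$, a block $(a,b)$ of size $2$ contributes at least
$$h_i+h_{i+1}+2\log\big(|\det a|^{1/2}+|\det b|^{1/2}\big).$$
In both cases the last term is $\log H(\det(b-xa))$. So the regular factor contributes at least $\chi''+\log H(g)$.

Let $\gamma'$ be the sum of the $\Psi(-\mathbf h)$ over the contracting chains, and let $\gamma'''$ be the sum of the $\Psi(\mathbf h)$ over the expanding chains. We have shown that
\begin{equation}\label{gamma}
\gamma\ge\log(\iota_1/\iota_0)+\gamma'+\log H(g)+\gamma'''.
\end{equation}
All four terms are non-negative, by Lemma~\ref{wulff} and Step~2. The function $\frac12x^2+x$ is superadditive on $[0,\infty)$, so the same lemma gives
\begin{equation}\label{areas}
-\chi'\le\tfrac12\gamma^2+\gamma,\qquad\chi'''\le\tfrac12\gamma^2+\gamma.
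\end{equation}

\medskip\noindent\emph{Step 4: the cases.} Suppose first that $\iota_0=p$. The quantity $\chi''+\chi'''$ is the entropy of $X$ modulo $U_0'$, and it does not depend on the lattice basis used to compute it. By (a), we may use a basis adapted to a flag spanned by points of $\Lambda_0\cap B/L$. Then \eqref{chord} shows that $\chi''+\chi'''\ge0$. Hence $\log p-\chi\le-\chi'$, and \eqref{areas} finishes this case.

If $\iota_0=1$ and $\iota_1=p$, then \eqref{gamma} gives $\gamma\ge\log p\ge\log H_p(\lambda)$.

Finally, suppose that $\iota_0=\iota_1=1$. Then $\pi_0$ and $\pi_1$ descend to the lattices of the regular factor. If $\pi_1$ is non-zero there, then the identity $\pi_1(\beta-\lambda\alpha)=0$ shows that $g(\lambda)\equiv0\pmod p$. So $\gamma\ge\log H_p(\lambda)$, by \eqref{gamma}.

Otherwise $\pi_0$ vanishes on $\Lambda_0\cap U_0''$. By (b) and Minkowski's theorem, $2B\cap U_0''$ has volume at most $1$. Every slice of $B$ parallel to $U_0''$ lies in a translate of this set, so $\chi'+\chi''\le0$. Hence $\chi\le\chi'''$ by \eqref{chi}, and \eqref{areas} completes the proof.
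\end{proof}

\section{The lower bound}

We now lift the progression of Proposition~\ref{amplify} to a lattice, retaining only its short relations.

\begin{proof}[Proof of Theorem~\ref{lower}]
Put $L=R^3$. For $0\le t\le n$, consider the space $\RR[x]_{\le t}^D$, which has dimension at most $R$. Let $\mathcal B_t$ be the box of vectors $\big(\sum_ja_{ij}x^j\big)_{i\le D}$ with $|a_{ij}|\le L\binom tjb_i$. On integer points, define $\pi(f_1,\dots,f_D)=\sum f_i(\lambda)v_i$. If $\alpha$ is inclusion and $\beta$ is multiplication by $x$, then
$$\mathcal B_{t+1}=\alpha\mathcal B_t+\beta\mathcal B_t,\qquad\pi\alpha=\pi,\qquad\pi\beta=\lambda\pi.$$

Call a subspace $E$ \emph{saturated} if every point of $\ker\pi$ in $E+L\mathcal B_t$ lies in $E$. Start from the zero subspace, and adjoin offending points $w_1,w_2,\dots$ one at a time. We arrive at a saturated rational subspace $E_t$ that is contained in every saturated subspace. The preimages of $E_{t+1}$ under $\alpha$ and $\beta$ are saturated, so both maps send $E_t$ into $E_{t+1}$.

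Each $w_i$ is congruent to some $w_i^*\in L\mathcal B_t$ modulo the real span of the earlier ones. Write a point of $E_t$ in the basis $(w_i^*)$, and subtract integer multiples of the $w_i$ in reverse order. This brings all its coordinates into $[-\frac12,\frac12]$. Hence $E_t\subset\ker\pi+RL\mathcal B_t$. Since $(RL+2)L\le R^{10}$, we deduce that
\begin{equation}\label{inside}
\pi\text{ maps every integer point of }E_t+2\mathcal B_t\text{ into }Q^*.
\end{equation}
Now $Q^*\ne\Zp$, by Proposition~\ref{amplify}. So $\pi$ vanishes on the group of integer points of $E_t$.

Let $\Lambda_t$ and $B_t$ be the images of the integer points and of $\mathcal B_t$ in the quotient by $E_t$. Then $\pi$, $\alpha$ and $\beta$ descend to these quotients. Conditions (a) and (b) of Proposition~\ref{trichotomy} hold by construction. We claim that
$$|Q|\le\vol B_t\le|Q^*|.$$

For the lower bound, note that $\Lambda_t\cap B_t/L$ has at least $|Q|$ points. By (a), $\Lambda_t$ has a fundamental domain inside $RB_t/L$. Its translates by these points are disjoint subsets of $B_t$.

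For the upper bound, some translate of $B_t$ contains at least $\vol B_t$ lattice points. Subtracting one of them, we obtain as many points in $2B_t$, with all differences in $2B_t$. Their images under $\pi$ are distinct by (b), and they lie in $Q^*$ by \eqref{inside}.

By Proposition~\ref{amplify} and the pigeonhole principle, there is $t<n$ such that
$$\gamma=\log\vol B_{t+1}-\log\vol B_t\le(1+O(\epsilon))k.$$
Moreover $\chi=\log\vol B_t$ equals $\log|A|+O(\epsilon\ell)$, so $\min\{\chi,\log p-\chi\}\ge(1-O(\epsilon))\ell$. Since $B_{t+1}=\alpha B_t+\beta B_t$, Proposition~\ref{trichotomy} shows that
$$\gamma\ge\log H_p(\lambda)\qquad\text{or}\qquad\gamma\ge(1-O(\epsilon))\sqrt{2\ell}-1.$$
In either case $k\ge(1-O(\epsilon))\Phi_p(\lambda,m)$, as required.
\end{proof}

\section{Constructions}

Each of the three alternatives in Proposition~\ref{trichotomy} corresponds to an example. These are the polydiscs that occur in the algebraic case~\cite{KP,CLalg}, a box in the manner of~\cite{KL}, and a Bohr set in the manner of~\cite{CLp}. For the last two we take binomial side lengths, and the following lemma shows that they do not collapse modulo $p$.

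\begin{lemma}\label{jensen}
If $g=\sum_{j\le t}a_jx^j\ne0$ and $|a_j|\le\binom tj$ for all $j$, then $H(g)\le e^t$.
\end{lemma}

\begin{proof}
Write $g=a\prod(x-\theta_i)$. For every $r>0$, Jensen's formula gives
$$\log|a|+\sum_i\log\max\{|\theta_i|,r\}\le t\log(1+r).$$
Integrate this against the probability measure $dr/(1+r)^2$ on $(0,\infty)$. The integral of $\log\max\{u,r\}$ is $\log(1+u)$, and the integral of $\log(1+r)$ is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Put $\ell=\log m$, $\Phi=\Phi_p(\lambda,m)$ and $G=\lceil\ell^{1/4}\rceil$. Write $\mathcal TB=B+\lambda B$. It suffices to find a set $B$ with
\begin{equation}\label{goal}
\big|\log|B|-\log z\big|=O(\ell^{3/4})\qquad\text{and}\qquad|\mathcal T^GB|\le e^{(G+O(1))\Phi}|B|.
\end{equation}
Indeed, one of the sets $\mathcal T^iB$ with $i<G$ then has the required properties.

\medskip\noindent\emph{Case 1: $\log H_p(\lambda)\le\sqrt{2\ell}$.} By multiplicativity, $H_p(\lambda)$ is attained by an irreducible $g\in\ZZ[x]$. It is not constant, since $\log p\ge2\ell$. Let it have degree $d$, leading coefficient $a$ and roots $\theta=\theta_1,\dots,\theta_d$. Then $d=O(\Phi)$ by \eqref{degree}. There is a ring homomorphism $\pi:\ZZ[\theta]\to\Zp$ with $\pi(\theta)=\lambda$.

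In $\QQ(\theta)\otimes\RR$, let $\Lambda_j$ be the lattice generated by $1,\theta,\dots,\theta^{d-1+j}$, so that $[\Lambda_G:\Lambda_0]\le|a|^G$. Let $D_u$ be the set on which every archimedean coordinate has modulus at most $u$, and put $B_u=\pi(\Lambda_0\cap D_u)$. The set $\mathcal T^GB_u$ lies in the image of the points of $\Lambda_G$ in the polydisc with radii $u(1+|\theta_i|)^G$. This polydisc is covered by $e^{O(d)}\prod(1+|\theta_i|)^G$ translates of $D_{u/2}$. Each translate meets each coset of $\Lambda_0$ in a set with at most $|B_u|$ images. Hence
$$|\mathcal T^GB_u|\le e^{O(d)}H(g)^G|B_u|.$$
In the same way, $|B_{2u}|\le e^{O(d)}|B_u|$. Since $|B_u|$ increases from $1$ to $p$, some $B_u$ satisfies \eqref{goal}.

\medskip
In the remaining cases $\log H_p(\lambda)>\sqrt{2\ell}$. Put $t=\lfloor\sqrt{2\ell}\rfloor$. By Lemma~\ref{jensen}, $\lambda$ satisfies no non-trivial relation $\sum a_j\lambda^j=0$ with $|a_j|\le\binom tj$. Let $\Pi_s=\prod_j\binom sj$. Then
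$$\Pi_s/\Pi_{s-1}=s^s/s!\le e^s,\qquad\log\Pi_t=\ell+O(\sqrt\ell\log\ell).$$

\medskip\noindent\emph{Case 2: $z=m$.} Take $B=\big\{\sum a_j\lambda^j:0\le a_j<\binom tj\big\}$. Then $|B|=\Pi_t$ and $|\mathcal T^GB|\le\Pi_{t+G}\le e^{G(t+G)}\Pi_t$. Since $G^2=O(\Phi)$, this gives \eqref{goal}.

\medskip\noindent\emph{Case 3: $z=p/m$.} Let
$$B(s,\rho)=\Big\{x\in\Zp:\|\lambda^jx/p\|_{\RR/\ZZ}\le\rho\binom sj^{-1}\text{ for }0\le j\le s\Big\},$$
and take $B=B(t,1)$. The pigeonhole principle gives $|B|\ge p/\Pi_t$. The identity
$$\binom sj^{-1}+\binom s{j+1}^{-1}=\frac{s+1}s\binom{s-1}j^{-1}$$
shows that $\mathcal TB(s,\rho)\subset B(s-1,\rho(s+1)/s)$. Hence $\mathcal T^GB\subset B(t-G,2)$.

For $s\le t$, consider the product over $0\le j\le s$ of the Fej\'er kernels of order $\lceil\binom sj/8\rceil$, evaluated at $\lambda^jx/p$. It is non-negative, and it is at least $e^{-O(t)}\Pi_s$ on $B(s,2)$. Its mean over $\Zp$ is $1$, because there are no short relations. So $|B(s,2)|\le e^{O(t)}p/\Pi_s$. Taking $s=t$ and $s=t-G$ gives \eqref{goal}.
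\end{proof}

\begin{proof}[Proof of Corollary~\ref{integers}]
Let $\lambda=\lambda_2/\lambda_1$ in $\Zp$. By Theorems~\ref{lower} and~\ref{upper}, it suffices to show that $H_p(\lambda)=M$. The polynomial $\lambda_1x-\lambda_2$ has height $M$. Suppose that $g$ has smaller height and vanishes at $\lambda$ modulo $p$. We may assume that $g(0)\ne0$, so that its degree $d$ is less than $\log_2M$. It is not divisible by $\lambda_1x-\lambda_2$, so $\lambda_1^dg(\lambda_2/\lambda_1)$ is a non-zero multiple of $p$. But this integer has modulus at most $M^dH(g)<p$, a contradiction.
\end{proof}

\section{Comments and further questions}

Theorems~\ref{lower} and~\ref{upper} determine the logarithm of the least ratio asymptotically as $m\to\infty$. They do not give its exact value at a fixed density, which the question in~\cite{FP} also asks for. We obtain the ratio itself up to a factor $1+o(1)$ from below only in the range of \eqref{exact}, and the exponent $9$ there is surely not the truth.

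\begin{question}
Fix $\delta>0$. Does \eqref{exact} hold as $m\to\infty$ whenever $\log m\ge(\frac12+\delta)\log^2H_p(\lambda)$?
\end{question}

It is also natural to consider longer sums.

\begin{question}
What is the analogue of $\Phi_p(\lambda,m)$ for $\lambda_1A+\dots+\lambda_rA$ when $r\ge3$?
\end{question}

One expects a minimum over the arithmetic varieties that pass through the point $(\lambda_1:\dots:\lambda_r)$ modulo $p$. Our proof uses $r=2$ in two places. An optimal pair extends to a stationary Markov chain, whereas an optimal $r$-tuple need not extend to a stationary random field. In addition, Kronecker's classification has no counterpart for three or more matrices.

\end{document}
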